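\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\LM}{\operatorname{LM}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\ra}{\longrightarrow}
\newcommand{\sm}{\smallsetminus}
\newcommand{\gD}{\mathsf D}
\newcommand{\gE}{\mathsf E}
\newcommand{\gP}{\mathsf P}
\newcommand{\gT}{\mathsf T}
\newcommand{\gG}{\mathsf G}
\newcommand{\gV}{\mathsf V}

\title{Link homotopy of any number of 2-spheres in 4-space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify link maps of $n$ 2-spheres into the 4-sphere up to link homotopy, for every $n$. Based link maps form an abelian group, which we identify with the fourth homology of an explicit space built from the free Milnor group. Schneiderman and Teichner proved that the Kirk invariants are complete for $n=2$. We show that they are complete exactly when $n\le 3$: their kernel is $(\Z/2)^3$ for $n=4$, and is infinite but finitely generated for $n\geq 5$. As a corollary, we prove the conjecture of Bartels and Teichner that a link map is trivial if all components but one are smoothly embedded.

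The proof trades surfaces for spheres, one component at a time, by the Hurewicz theorem, and then uses that link concordance implies link homotopy. Freedman's disk embedding theorem is not needed.
\end{abstract}

\maketitle

\section{Introduction and Statements of Results}

Maps $f_1,\dots,f_n:S^2\to S^4$ with pairwise disjoint images form a \emph{link map} $f$, and a deformation which keeps the images disjoint is a \emph{link homotopy}. Milnor \cite{M} introduced this relation for circles in 3-space, where the classification was finished by Habegger and Lin \cite{HL}. For 2-spheres in $S^4$, Schneiderman and Teichner \cite{ST} settled the case $n=2$ by proving that the two self-intersection invariants of Kirk \cite{Ki} determine the link homotopy class. In this paper we treat all $n\geq 2$.

As in \cite{HL}, a group appears after a choice of basing. A \emph{basing} of $f$ consists of \emph{whiskers} $w_i$, which are paths from a base point $*$ outside the image of $f$ to $f_i(s_0)$, such that $w_i$ misses $f_j$ for $j\neq i$. Here $s_0$ is the base point of $S^2$. Let $\LM_n$ be the set of based link maps up to homotopy through based link maps. Connected sum along the whiskers makes it a monoid.

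Let $G$ be the \emph{free Milnor group}: it has generators $x_1,\dots,x_n$, and the relations say that each $x_i$ commutes with all its conjugates. For $g$ a word in the generators other than $x_i$, the \emph{partial conjugation} $\chi_{i,g}$ is the automorphism which sends $x_i$ to $g^{-1}x_ig$ and fixes the other generators. In Section~\ref{sec:space} we build from $G$ a CW complex $Y$ on which the partial conjugations act.

\begin{thm}\label{thm:main}
For every $n$, the monoid $\LM_n$ is an abelian group and there is an isomorphism
\[
\theta:\LM_n\overset{\cong}{\ra}\pi_4(Y)\cong H_4(Y).
\]
Two link maps are link homotopic, disregarding basings, if and only if their invariants $\theta$ are related by partial conjugations. In particular, $f$ is link homotopically trivial if and only if $\theta(f)=0$.
\end{thm}

To make this concrete we compare $\theta$ with self-intersections. We have $G=N_i\rtimes G_i$, where $N_i$ is the abelian normal closure of $x_i$ and $G_i$ is the free Milnor group on the other generators. A basing determines a homomorphism to $G_i$ from the fundamental group of the complement of $\bigcup_{j\neq i}f_j$. Wall's intersection form then gives the \emph{Kirk invariants}
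\[
\sigma_i(f):=\lambda(f_i,f_i)\in\Lambda_i:=\Z[G_i],\qquad \sigma:=(\sigma_1,\dots,\sigma_n).
\]
For $n\geq3$ they are due to Stirling \cite{St} and to Audoux, Meilhan and Yasuhara \cite{AMY}.

\begin{thm}\label{thm:kirk}
The homomorphism $\sigma$ is injective on $\LM_n$ if and only if $n\le3$. Its kernel is $(\Z/2)^3$ for $n=4$, and is infinite and finitely generated for $n\geq5$.
\end{thm}

Thus two 3-component link maps are link homotopic exactly when their Kirk invariants agree for suitable basings. For each $n\geq4$, on the other hand, there are link maps with vanishing Kirk invariants which are not link homotopically trivial.

One chain complex computes both the kernel and the cokernel of $\sigma$. Let $J_i$ be the kernel of the surjection
\[
e_i:\Lambda_i\ra N_i,\qquad g\mapsto gx_ig^{-1},
\]
and let $J_i^\iota$ consist of the elements of $J_i$ fixed by the involution $\iota(g)=g^{-1}$. Let $C(G)$ be the bar complex, with $C_k(G)=\Z[G^k]$, and let $F_i^s$ be the subcomplex given by the $s$th powers of the ideals $\ker(\Z[G^k]\to\Z[G_i^k])$. The quotient
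\[
\overline C:=C(G)/(F_1^3+\dots+F_n^3)
\]
is free abelian of finite rank in each dimension.

\begin{thm}\label{thm:sequence}
For every $n$ there is an exact sequence
\[
0\ra H_4(\overline C)\ra\LM_n\overset{\sigma}{\ra}J_1^\iota\oplus\dots\oplus J_n^\iota\ra H_3(\overline C)\ra0.
\]
For $n=3$ it takes the form
\[
0\ra\LM_3\overset{\sigma}{\ra}J_1^\iota\oplus J_2^\iota\oplus J_3^\iota\ra\Z^7\oplus(\Z/2)^2\ra0.
\]
\end{thm}

For $n=2$ the basing does not affect $\sigma$, we have $J_i^\iota=z\cdot\Z[z]$ with $z=2-x-x^{-1}$, and the outer terms are $0$ and $\Z$. This is the exact sequence of \cite{ST}. The results of that paper are not used in our proof.

\subsection{Link maps with one singular component}
Bartels and Teichner \cite{BT} proved that every smooth link of 2-spheres in $S^4$ is link homotopically trivial. They conjectured that one component may be allowed to be singular. The case $n=2$ is proved in \cite{ST}, even when the embedded component is wild. We obtain the conjecture for all $n$.

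\begin{cor}\label{cor:embedded}
If $f_1,\dots,f_{n-1}$ are smooth embeddings, then the link map $(f_1,\dots,f_n)$ is link homotopically trivial.
\end{cor}

\subsection{Related work}
Fenn and Rolfsen \cite{FR} found the first nontrivial link map of two 2-spheres, and Kirk \cite{Ki} determined the image of $\sigma$ for $n=2$. The injectivity proof in \cite{ST} combines Freedman's disk embedding theorem with a long construction of Whitney disks.

For more components, the work known to us concerns invariants and examples. Stirling \cite{St} determined the effect of a change of basing on $\sigma$ for $n=3$, and so obtained an invariant of unbased link maps. He also showed that connected sum is not well defined without basings once $n\geq3$. In \cite{AMY}, numerical invariants are extracted from the double point loops for all $n$, and Stirling's invariant is singled out as the best candidate for a complete invariant when $n=3$. Theorem~\ref{thm:kirk} shows that it is complete, and that its analogue for more components is not. Our examples with $\sigma=0$ come from transversality, and we do not have pictures of them.

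\subsection{Main ideas}
Encoding a link as a map from the ambient sphere to a classifying space is an idea from link concordance, due to Orr \cite{O} and Le Dimet \cite{LD}, see also Cochran \cite{Co}. Our space $Y$ is a union of $n$ spaces $Z_i$ along $BG$. A map to $Z_i$ records the $i$th component only through its homology class in a $G_i$-cover. So a component may be exchanged for any homologous one, and its double points never have to be followed.

Transversality turns a map from $S^4$ or $D^5$ to $Y$ into $n$ disjoint singular manifolds of codimension two. As in \cite{BT}, finger moves on $n-1$ of them make the fundamental group of their complement a free Milnor group. The $G_i$-cover is then simply connected, and the Hurewicz theorem turns the remaining manifold into a sphere or a ball. Repeating this for each component classifies link maps up to link concordance. The following theorem then gives link homotopy.

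\begin{thm}[{\cite[Theorem 5]{BT}}, see also \cite{BPT}]\label{thm:BT}
Suppose that $n$ maps $S^2\times[0,1]\to S^4\times[0,1]$ have disjoint images, and that under each of them the preimage of $S^4\times\{t\}$ is $S^2\times\{t\}$ for $t=0,1$. Then the link maps at the two ends are link homotopic.
\end{thm}

Sections~\ref{sec:space}--\ref{sec:unlinking} contain this geometric argument. Section~\ref{sec:homology} computes the homology of $Y$, using facts about filtered bar complexes which are proved in the Appendix. Corollary~\ref{cor:embedded} is derived in Section~\ref{sec:embedded}. In Section~\ref{sec:lie} we reduce Theorem~\ref{thm:kirk} to the homology of a Lie ring, which we compute by hand.

\section{A classifying space for link maps}\label{sec:space}

\subsection{Milnor groups}
We use the following facts from \cite{M}, see also \cite[\S2]{BT} and \cite{D}. If a group is normally generated by finitely many elements, each commuting with its conjugates, then it is nilpotent and is generated by these elements. In particular it is finitely presented and Hopfian. The Magnus expansion $x_i\mapsto1+X_i$ embeds $G$ into the units of
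\[
R:=\Z\langle X_1,\dots,X_n\rangle/(\text{monomials with a repeated letter}),
\]
and each $N_i$ is free abelian of finite rank.

A link map is \emph{generic} if it is a smooth immersion with only transverse double points, none of them at the points $f_i(s_0)$. The case $\Gamma=G$ of the next lemma is known, see \cite{AMY}, where it is attributed to Krushkal, and \cite{St}.

\begin{lem}\label{lem:rho}
Let $f$ be a generic link map with exterior $M$ and meridians $m_1,\dots,m_n\in\pi_1M$. Let $y_1,\dots,y_n$ be elements of a nilpotent group $\Gamma$. Assume that the conjugates of $y_i$ commute with each other whenever $f_i$ has a double point. Then there is a unique homomorphism $\pi_1M\to\Gamma$ with $m_i\mapsto y_i$.
\end{lem}

\begin{proof}
By Alexander duality, $H_1M$ is free on the $m_i$ and $H_2M$ is generated by the Clifford tori of the double points. By induction we may assume the result for $\Gamma/A$, where $A$ is central. The obstruction to lifting to $\Gamma$ lies in $H^2(M;A)=\Hom(H_2M,A)$. The two generators of a Clifford torus of $f_i$ lift to conjugates of $y_i$, which commute, so the obstruction vanishes. The lifts form a torsor under $\Hom(H_1M,A)$, hence exactly one of them sends each $m_i$ to $y_i$.
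\end{proof}

\subsection{The space for one component}\label{sec:Z}
Let $\pi$ be a torsion-free group, $\Lambda=\Z[\pi]$, and $e:\Lambda\to N$ a surjection of left modules with kernel $J$, where $N$ is free abelian. Define a simplicial module by $A_p=\Lambda^p\oplus N$. The degeneracies insert zeros, and
\[
d_j(a_1,\dots,a_p;c)=
\begin{cases}
(a_2,\dots,a_p;c)&j=0,\\
(a_1,\dots,a_j+a_{j+1},\dots,a_p;c)&0<j<p,\\
(a_1,\dots,a_{p-1};e(a_p)+c)&j=p.
\end{cases}
\]
Let $Z=Z(\pi,N)$ be the realization of the bisimplicial set whose $p$th column is the nerve of $A_p\rtimes\pi$. This is the classifying space of the crossed module $\Lambda\to N\rtimes\pi$, compare \cite{Lo}. The column $p=0$ is the subcomplex $B=B(N\rtimes\pi)$.

The projection $A_1\rtimes\pi\to\Lambda$ is a crossed homomorphism, and the alternating sum of its three pullbacks to $A_2\rtimes\pi$ is zero. So it is a cocycle of bidegree $(1,1)$ and defines a class
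\[
u\in H^2(Z,B;\Lambda).
\]

\begin{lem}\label{lem:Z}
We have $\pi_1Z=\pi$, $\pi_2Z=J$ and $\pi_kZ=0$ for $k\geq3$. Moreover, $\pi_k(Z,B)=0$ for $k\neq2$. Evaluating $u$ gives an isomorphism $\pi_2(Z,B)\cong\Lambda$, under which the boundary map is $e$.
\end{lem}

\begin{proof}
The $\pi$-cover of $(Z,B)$ is equivalent to the classifying spaces of the pair of simplicial abelian groups $(A_\bullet,N)$. The normalized chain complex of $A_\bullet$ is $e:\Lambda\to N$, and that of $A_\bullet/N$ is $\Lambda$ in degree one. This gives the homotopy groups. An element $a\in\Lambda$ is represented by the square $\Delta^1\times\Delta^1$ labelled $(a;0)$, which we orient so that its boundary is $e(a)$.
\end{proof}

\begin{defi}
Let $Z_i=Z(G_i,N_i)$, formed using $e_i$, and let $u_i$ be its class $u$. Each $Z_i$ contains $B=BG$. The space $Y$ is the union of $Z_1,\dots,Z_n$ along $B$.
\end{defi}

By van Kampen's theorem, $Y$ is simply connected. A partial conjugation $\chi=\chi_{i,g}$ preserves every $N_j$. For $j\neq i$ let it act on $\Lambda_j=\Z[G/N_j]$ by the induced ring automorphism, and let it act on $\Lambda_i$ by $a\mapsto ag^{-1}$. These maps commute with the $e_j$. They give automorphisms of the simplicial groups $\Lambda_j^p\rtimes G$ which define the $Z_j$, and hence a homeomorphism of $Y$.

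\section{Marked link maps}\label{sec:marked}

\subsection{Markings and replacements}
Let $X$ be $S^4$ or $D^5$, and let $m=\dim X$. A \emph{system} in $X$ consists of $n$ generic smooth maps $h_i:\Sigma_i\to X$ with disjoint images. Here $\Sigma_i$ is a compact oriented $(m-2)$-manifold, possibly empty or disconnected, and $h_i^{-1}(\partial X)=\partial\Sigma_i$. Cross caps are allowed if $m=5$. The singular set of $h_i$ has codimension at least two in $\Sigma_i$, so all meridians to $h_i$ are conjugate if $\Sigma_i$ is connected.

We write $\nu_i$ for disjoint regular neighborhoods of the images, $M$ for the closure of their complement, and $E_i=M\cup\nu_i$. If $P\subset X$ is a compact submanifold of codimension zero, $\partial_0P$ denotes its frontier in $X$. Poincar\'e duality reads
\[
H^2(P,\partial_0P;\Lambda_i)\cong H_{m-2}(P,P\cap\partial X;\Lambda_i).
\]

\begin{defi}
A \emph{marking} of a system is a map $\phi:X\to Y$ with $\phi(M)\subset B$ and $\phi(\nu_i)\subset Z_i$, together with a lift of each $h_i$ to the $G_i$-cover $\widetilde E_i$ pulled back from $Z_i$. We require that the class of the lifted $h_i$ is Poincar\'e dual in $\nu_i$ to $\phi^*u_i$.
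\end{defi}

Thus $\phi^*u_i$ evaluates on a meridian disk of $h_i$ to a group element $g\in G_i$. By Lemma~\ref{lem:Z}, a marking sends meridians of $h_i$ to conjugates of $x_i$.

\begin{lem}\label{lem:compress}
Suppose that $\phi$ maps $(P,\partial_0P)$ to $(Z_i,B)$. Let $h_i$ be a generic map into $P\sm\partial_0P$, with a lift that is dual in $P$ to $\phi^*u_i$, and let $\nu_i\subset P\sm\partial_0P$ be a regular neighborhood of its image. Then $\phi|_P$ is homotopic in $Z_i$, rel $\partial_0P$, to a map $\psi$ which sends $A=\overline{P\sm\nu_i}$ into $B$, and for which $\psi^*u_i$ is dual to $h_i$ in $\nu_i$.
\end{lem}

\begin{proof}
The dual of $h_i$ in $\nu_i$ is a class $v\in H^2(P,A;\Lambda_i)$ which restricts to $\phi^*u_i\in H^2(P,\partial_0P;\Lambda_i)$. Triangulate $P$ with $A$ as a subcomplex, and push the 1-skeleton into $B$. Then $\phi^*u_i$ is represented by the cocycle which assigns to each 2-cell its class in $\pi_2(Z_i,B)=\Lambda_i$.

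Sweeping a 1-cell not contained in $\partial_0P$ across an element of $\pi_2(Z_i,B)$ changes this cocycle by the corresponding coboundary. So we can make it equal to a representative of $v$ which vanishes on $A$. The 2-cells of $A$ now compress into $B$ rel boundary. The higher cells of $A$ follow, since $\pi_k(Z_i,B)=0$ for $k\geq3$.
\end{proof}

We will mostly use the lemma in the following form. Suppose a system is marked and $\nu_i\subset P\subset E_i$. Then \emph{$h_i$ can be replaced by any lifted generic map that is homologous to it in $H_{m-2}(P,P\cap\partial X;\Lambda_i)$, at the cost of a homotopy of the marking supported in $P$.} We call this a \emph{replacement}. It includes homotopies of $h_i$ in $E_i$, and also the shrinking of $\nu_i$.

\subsection{The invariant $\theta$}
A marking of a generic based link map is \emph{based} if $\phi(*)$ is the base point of $B$, each $w_i$ lies in $E_i$, and the lift of $f_i$ is the one determined by $w_i$. The last condition depends only on the homotopy class of $w_i$ in $E_i$.

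\begin{lem}\label{lem:theta}
Every generic based link map has a based marking $\phi$. The class $\theta(f):=[\phi]\in\pi_4(Y)$ depends only on the class of $f$ in $\LM_n$.
\end{lem}

\begin{proof}
We may assume that $w_i$ meets $\nu_i$ in a radius of a meridian disk $D_i$. This defines meridians $m_i\in\pi_1M$. The neighborhood $\nu_i$ is built from $\partial\nu_i$ by attaching the 2-cell $D_i$, then 3-cells and a 4-cell. So a based map with $\phi(M)\subset B$ and $\phi(\nu_i)\subset Z_i$ is a based marking precisely if each $D_i$ maps to $1\in\pi_2(Z_i,B)=\Lambda_i$. This forces $m_i\mapsto x_i$.

For existence, define $\phi:M\to B$ by Lemma~\ref{lem:rho} and send $D_i$ to $1$. The obstruction to extending over the 3-cells has values in $\pi_2Z_i\subset\Lambda_i$, and it is the coboundary of the cochain $D_i\mapsto1$. This cochain is a cocycle, because it is dual to the lifted sphere $f_i$. There is no further obstruction, since $\pi_3Z_i=0$.

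Two based markings are homotopic on $M$ by the uniqueness in Lemma~\ref{lem:rho}. Once they agree on $M$, they are homotopic rel boundary on $D_i$, because $\pi_2Z_i$ injects into $\pi_2(Z_i,B)$. The homotopy extends over $\nu_i$, because $\pi_3Z_i=\pi_4Z_i=0$.

By uniform continuity, a based link homotopy can be broken into finitely many steps between generic link maps, each of which moves only one pair $(f_i,w_i)$. For such a step, first shrink the other $\nu_j$ so that they miss its track. Then make a replacement in a neighborhood $P$ of $\nu_i$ and the track of $f_i$, chosen to miss $*$ and the other whiskers. The resulting marking is again based.
\end{proof}

Identify the coinvariants $(\Lambda_i\otimes\Lambda_i)_{G_i}$ with $\Lambda_i$ by $g\otimes g'\mapsto g^{-1}g'$. Since intersections are dual to cup products, we have
\begin{equation}\label{eq:cup}
\sigma_i(f)=\langle u_i\cup u_i,\ \phi_*[\nu_i,\partial\nu_i]\rangle.
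\end{equation}

\subsection{Connected sum}
Choose a small ball $D$ around $*$ which misses $f$ and meets each whisker in a fixed radius, and make the whiskers disjoint outside $D$. By general position this can also be arranged throughout a based link homotopy. Identify the closure of $S^4\sm D$ with $[0,1]\times D^3$, so that $w_i$ enters through the middle of a segment $[0,1]\times q_i$, for distinct points $q_i\in\partial D^3$.

To form $f\# f'$, stack two such blocks. Tube $f_i$ to $f_i'$ along their whiskers and the $i$th segment, pushed slightly inwards. The new whisker runs from the middle of the segment straight to the tube. This operation is associative on $\LM_n$, and its unit $0$ is represented by $n$ constant maps.

\begin{lem}\label{lem:additive}
$\theta(f\# f')=\theta(f)+\theta(f')$.
\end{lem}

\begin{proof}
Take based markings which are constant on $D$. Stacking them gives a representative of $\theta(f)+\theta(f')$ which marks the system $h_i=f_i\amalg f_i'$. The $i$th tube joins the chosen lifts of $f_i$ and $f_i'$. So adding it is a replacement, supported away from the other whiskers.
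\end{proof}

\section{Realization and unlinking: Proof of Theorem~\ref{thm:main}}\label{sec:unlinking}

\subsection{From maps to spheres and balls}

\begin{prop}\label{prop:spheres}
\begin{enumerate}
\item Every map $S^4\to Y$ is homotopic to a marking of a link map.
\item If a marking of a link map $f$ is null homotopic, then the $f_i$ extend to a system of maps $D^3\to D^5$.
\end{enumerate}
\end{prop}

\begin{proof}
We treat both cases together. Let $\phi:X\to Y$ be the given map in case (1), and an extension of the marking over $D^5$ in case (2).

\emph{Step 1: Finding a marked system.} Up to homotopy equivalence, $Y$ is obtained from $B$ and disjoint copies of the $Z_i$ by inserting $n$ cylinders $B\times[0,1]$. Make $\phi$ transverse to the middle of each cylinder, and collapse the cylinders again. This gives disjoint submanifolds $P_i\subset X$ of codimension zero such that $\phi(P_i)\subset Z_i$, while the closure of their complement maps to $B$. In case (2) we work rel boundary, so that $P_i\cap\partial X$ is the neighborhood of $f_i$.

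Oriented bordism agrees with homology in dimensions at most three. So the dual of $\phi^*u_i$ is represented by a map $h_i$ from an oriented manifold to the $G_i$-cover of $P_i$. In case (2) its boundary is bordant to the lift of $f_i$ in the cover of $P_i\cap\partial X$. We glue on such a bordism to get $\partial h_i=f_i$. Now make the $h_i$ generic and apply Lemma~\ref{lem:compress} in each $P_i$. None of the replacements below will change $\partial h_i$.

\emph{Step 2: Connecting the $\Sigma_i$.} By adding small spheres we make every $\Sigma_i$ nonempty. The image of $\pi_1M\to G$ then contains a conjugate of every generator. As $G$ is nilpotent, this map is onto, and so each $\widetilde E_i$ is connected. Tube the components of $h_i$ together along arcs which join their chosen lifts. This is a replacement.

\emph{Step 3: Making $\widetilde E_i$ simply connected.} Fix $i$. Since $X$ is simply connected and the $\Sigma_j$ are connected, $\pi_1E_i$ is normally generated by one meridian $m_j$ for each $j\neq i$. Its quotient by all commutators $[m_j,gm_jg^{-1}]$ is finitely presented, so finitely many of them normally generate the kernel.

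A finger move of $h_j$ along an arc representing $g$ adds the relation $[m_j,gm_jg^{-1}]=1$ to the fundamental group of the complement. See \cite{Ca} for $m=4$ and \cite[\S3]{BT} for $m=5$. The arc misses the other components by general position, so the move is a replacement. After finitely many moves, $\pi_1E_i$ is generated by the $m_j$, and each of them commutes with its conjugates. We get surjections
\[
G_i\ra\pi_1E_i\overset{\phi_*}{\ra}G_i.
\]
As $G_i$ is Hopfian, both are isomorphisms. Hence $\widetilde E_i$ is simply connected.

\emph{Step 4: Applying the Hurewicz theorem.} In case (1), the class of $h_i$ in $H_2(\widetilde E_i)$ is now represented by a 2-sphere. In case (2), the lift of $f_i$ is null homologous in $\widetilde E_i$, so it extends to a map $\Delta:D^3\to\widetilde E_i$. The difference of $h_i$ and $\Delta$ is a class in $H_3(\widetilde E_i)$. For a simply connected space the Hurewicz map $\pi_3\to H_3$ is onto, so we can add a 3-sphere to $\Delta$ to make this difference zero. In either case, a replacement with $P=E_i$ turns $\Sigma_i$ into $S^2$ or $D^3$.

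Carry out Steps 3 and 4 for $i=1,\dots,n$ in turn. A component which has been treated is afterwards changed only by finger moves, so it remains a sphere or a ball.
\end{proof}

\subsection{Changing the basing}

\begin{lem}\label{lem:basing}
\begin{enumerate}
\item If generic link maps $f,f'$ are link homotopic and $f$ is based, then $f=f'$ in $\LM_n$ for some basing of $f'$.
\item With any basing, the unlink represents $0\in\LM_n$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) A generic link homotopy misses $*$. It is a sequence of isotopies and of finger, Whitney and cusp moves supported in small balls \cite[Ch.~1]{FQ}. We drag the whiskers along during the isotopies, and push them off each ball before the move takes place.

(2) Let the $f_i$ bound disjoint 3-balls $\Delta_i$. Treat $i=1,\dots,n$ in turn. Since $w_i$ may cross $f_i$, we can push it off the interior of $\Delta_i$. Then pull $\Delta_i$ back along $w_i$ until it is close to $*$, by an isotopy supported near $\Delta_i\cup w_i$. This drags any whisker that passes through $\Delta_i$. It does not move the other spheres, nor the short whiskers which were treated earlier. At the end, the sets $\Delta_i\cup w_i$ meet only in $*$, and the spheres can be shrunk to points.
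\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:spheres}(1), every class in $\pi_4(Y)$ is represented by a marking of a link map. We may assume that $*\in M$ maps to the base point. As each $\widetilde E_i$ is connected, there are whiskers which determine the given lifts. So $\theta$ is onto.

Suppose $\theta(f)=0$. By Proposition~\ref{prop:spheres}(2), $f$ bounds disjoint singular 3-balls in $D^5$. Join a regular point of each ball to a common point by disjoint arcs, and remove a neighborhood of this tree. What remains is a link concordance from $f$ to the unlink. By Theorem~\ref{thm:BT} and Lemma~\ref{lem:basing}, $f=0$ in $\LM_n$.

Given any $f$, choose $f'$ with $\theta(f')=-\theta(f)$. By Lemma~\ref{lem:additive} and the previous paragraph, $f\# f'=0=f'\# f$. So $\LM_n$ is a group and $\theta:\LM_n\to\pi_4(Y)$ is an isomorphism.

Next let $\phi$ be a based marking, and change $w_i$ by a loop in $E_i$ which maps to $g\in G_i$. The meridian disk at the end of the new whisker maps to $g\in\pi_2(Z_i,B)$, and the other meridian disks still map to $1$. Hence $\chi_{i,g}\circ\phi$ is a based marking for the new basing. Every $g$ occurs, and any two basings are related by changing one whisker at a time. Together with Lemma~\ref{lem:basing}(1), this proves the statement about unbased link maps.

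Finally, $\pi_4(Y)\cong H_4(Y)$ because $Y$ is 3-connected. We prove this in Proposition~\ref{prop:Y} below.
\end{proof}

\section{The homology of $Y$: The exact sequence of Theorem~\ref{thm:sequence}}\label{sec:homology}

\subsection{Filtered bar complexes}
For a $\pi$-module $A$, let $F^sC(A\rtimes\pi)$ be given in dimension $k$ by the $s$th power of $\ker(\Z[(A\rtimes\pi)^k]\to\Z[\pi^k])$. For $\pi=1$ this defines $F^sC(A)$, and for $G=N_i\rtimes G_i$ it is $F_i^s$.

Let $L\subset R$ be the Lie ring generated by the $X_i$. It is the free Lie ring modulo all brackets with a repeated letter. It is graded by \emph{multidegrees} $d=(d_1,\dots,d_n)$, where $d_i$ counts the letter $X_i$. The Chevalley--Eilenberg complex $\wedge^*L$ and its homology $H_*(L)$ inherit this grading. The following proposition is proved in the Appendix.

\begin{prop}\label{prop:bar}
Let $s\geq1$.
\begin{enumerate}[\rm(a)]
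\item Let $A$ be a $\pi$-module which is free abelian. Then $F^sC(A\rtimes\pi)$ is a subcomplex. It is chain equivalent to $C(\pi;F^sC(A))$, naturally and compatibly as $s$ varies. The group $H_q(F^sC(A))$ vanishes for $q<s$, and maps isomorphically to $H_q(A)=\wedge^qA$ for $q\geq s$.
\item The complex $C(G)/\sum_iF_i^s$ has a basis, finite in each dimension, whose elements carry multidegrees in $\{0,\dots,s-1\}^n$. The differential does not lower any $d_i$, and its part that preserves the multidegree $d$ has homology $H_*(L)_d$. The rational homology of the complex is the direct sum of the $H_*(L)_d\otimes\Q$ over these $d$.
\item The kernel $K^s$ of the sum map $\bigoplus_iF_i^s\to C(G)$ has $H_k(K^s)=0$ for $k\le s$.
\end{enumerate}
\end{prop}

\subsection{One component}
Let $Z=Z(\pi,N)$ be as in Section~\ref{sec:Z}. Its homology is computed by the total complex $C(Z)$ of the double complex whose $p$th column is $C(A_p\rtimes\pi)$ modulo the degeneracies in $p$. The column $p=0$ is $C(B)$. We filter each column by $F^s$ and put
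\[
Q^s:=C(Z)/(C(B)+F^sC(Z)).
\]

\begin{lem}\label{lem:Q}
\begin{enumerate}
\item If $s\geq2$, then $H_k(F^sC(Z))=0$ for $k\le s+1$.
\item The homology of $Q^2$ is $\Z$, in dimension two.
\item $H_5(Q^3)=0$, and evaluating $u\cup u$ gives an isomorphism $H_4(Q^3)\cong J^\iota$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By Proposition~\ref{prop:bar}(a), it is enough to treat the total complex of $F^sC(A_\bullet)$. Its spectral sequence has $E^2_{p,q}=\pi_p(\wedge^qA_\bullet)$ for $q\geq s$, and zero otherwise. The simplicial subgroup $p\mapsto J^p$ of $A_\bullet$ has the same homotopy groups as $A_\bullet$. Both are free abelian in each dimension, so they are homotopy equivalent. Now $\wedge^q(J^0)=0$, and for $q\geq2$ the differential $\wedge^q(J^2)\to\wedge^qJ$ is onto, since
\[
(a_1,0)\wedge(0,a_2)\wedge\dots\wedge(0,a_q)\longmapsto-a_1\wedge\dots\wedge a_q.
\]
So $E^2_{p,q}=0$ unless $p\geq2$ and $q\geq s$.

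(2) By Proposition~\ref{prop:bar}(a), the $q$th homology of the $p$th column of $F^s/F^{s+1}$ is $H_{q-s}(\pi;V_{p,s})$, where $V_{p,s}$ is $\wedge^sA_p$ modulo degeneracies. For $p\geq1$ and $s\le2$, the only nonzero modules of this kind are
\[
V_{1,1}=\Lambda,\qquad V_{1,2}=\wedge^2\Lambda\oplus(\Lambda\otimes N),\qquad V_{2,2}=\Lambda\otimes\Lambda.
\]
They are free over $\Lambda$, because $\pi$ is torsion-free and $N$ is free abelian. Only $V_{1,1}$ contributes to $Q^2$, which proves (2).

(3) It follows that in dimensions at least three, $Q^3$ has the homology of the complex $(V_{2,2})_\pi\to(V_{1,2})_\pi$, placed in dimensions four and three, with the possible exception of the incoming map from $H_*(Q^2)$; that map lands in dimension one, so there is no exception. By the formulas for the $d_j$, the differential sends $a\otimes b$ to $(-a\wedge b,\ a\otimes e(b))$. Identify $(V_{2,2})_\pi$ with $\Lambda$ by $b\mapsto1\otimes b$. The group $(\wedge^2\Lambda)_\pi$ is $\Lambda$ modulo the span of $1$ and all $g+g^{-1}$, and this span is the group $\Lambda^\iota$ of $\iota$-invariant elements. So the differential becomes
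\[
\Lambda\ra\Lambda/\Lambda^\iota\oplus N,\qquad b\mapsto(-b,e(b)).
\]
Its kernel is $J^\iota$.

Up to sign, $u\cup u$ is the cochain of bidegree $(2,2)$ given by the cup product of the two crossed homomorphisms $A_2\rtimes\pi\to\Lambda$ which project to $a_1$ and $a_2$. It is bilinear in the $A_2$-coordinates, so it vanishes on $F^3$. On the class $(a,0;0)\wedge(0,b;0)$ it takes the value $a\otimes b$. Hence it induces the above identification, up to sign.
\end{proof}

\subsection{All components}

\begin{prop}\label{prop:Y}
The space $Y$ is 3-connected, and the classes $u_i\cup u_i$ give an exact sequence
\[
0\ra H_4(\overline C)\ra H_4(Y)\ra J_1^\iota\oplus\dots\oplus J_n^\iota\ra H_3(\overline C)\ra0.
\]
\end{prop}

\begin{proof}
The union $C(Y)$ of the $C(Z_i)$ along $C(G)$ computes $H_*(Y)$. For $s\geq2$ let $S^s\subset C(Y)$ be the sum of the $F^sC(Z_i)$. There is an exact sequence
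\[
0\ra K^s\ra\bigoplus_iF^sC(Z_i)\ra S^s\ra0.
\]
By Proposition~\ref{prop:bar}(c) and Lemma~\ref{lem:Q}(1), $H_k(S^s)=0$ for $k\le s+1$. So in this range $H_k(Y)$ is the homology of the middle term of
\[
0\ra C(G)/\textstyle\sum_iF_i^s\ra C(Y)/S^s\ra\bigoplus_iQ_i^s\ra0,
\]
where $Q_i^s$ is the complex $Q^s$ of $Z_i$.

First take $s=2$. In multidegrees with all $d_i\le1$, the ring $L$ agrees with the free Lie ring. By Proposition~\ref{prop:bar}(b), the homology of the left term is therefore $\Z$ in dimension zero and $\Z^n$ in dimension one. The right term has homology $\Z^n$ in dimension two. Hence $H_3(Y)=0$, and
\[
0\ra H_2(Y)\ra\Z^n\ra\Z^n\ra H_1(Y)=0
\]
is exact, so $H_2(Y)=0$. As $Y$ is simply connected, it is 3-connected.

Now take $s=3$. By Lemma~\ref{lem:Q}(3), the long exact homology sequence is the one claimed.
\end{proof}

This completes the proof of Theorem~\ref{thm:main}. Together with \eqref{eq:cup}, it also gives the first sequence of Theorem~\ref{thm:sequence}.

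\section{One singular component: Proof of Corollary~\ref{cor:embedded}}\label{sec:embedded}

We may assume that $f$ is generic and based, and we will show that $\theta(f)=0$. As in \cite{BT}, we lift to deeper nilpotent quotients of a free group. Let $\Pi_k$ be the free group on $x_1,\dots,x_{n-1}$ modulo the $k$th term of its lower central series. For $k\geq n$ it maps onto $G_n$. Call a tower of abelian groups \emph{pro-zero} if each term receives the zero map from some later term. We use two known facts:
\begin{itemize}
\item For $p\geq2$ the tower $\{H_p(\Pi_k)\}_k$ is pro-zero \cite{BK}, \cite[Theorem 3]{BT}.
\item The powers of the augmentation ideal $I\subset\Z[\Pi_k]$ intersect in zero, since $\Pi_k$ is finitely generated, torsion-free and nilpotent \cite{Je}.
\end{itemize}

Let $Z^{(k)}=Z(\Pi_k,N_n)$, with its subcomplex $B^{(k)}$ and its natural map to $Z_n$. The group $N_n\rtimes\Pi_k$ is nilpotent, and only $f_n$ has double points. So Lemma~\ref{lem:rho} gives a map $M\to B^{(k)}$ with $m_i\mapsto x_i$. As in Lemma~\ref{lem:theta}, it extends to $\psi:E_n\to Z^{(k)}$ with $\psi^*u$ dual to $f_n$, and the composite $E_n\to Z_n$ extends to a based marking of $f$.

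Let $W$ be the closed manifold obtained from $E_n$ by filling each boundary component $S^2\times S^1$ with $D^3\times S^1$. Since $B^{(k)}$ is aspherical, $\psi$ extends over $W$, sending the fillings to $B^{(k)}$. Put $\xi=\psi_*[W]\in H_4(Z^{(k)})$. The image of $\xi$ in $H_4(Y)$ differs from $\theta(f)$ by the classes of the 4-spheres $\nu_j\cup(D^3\times S^1)\to Z_j$, for $j<n$. These vanish, because $\pi_4Z_j=0$. So $\xi$ maps to $\theta(f)$.

By Alexander duality, $H_2(E_n)=0$ and $H_1(E_n)$ is free. Induction on $r$ gives $H_2(E_n;\Z[\Pi_k]/I^r)=0$. Hence $\lambda(f_n,f_n)\in\Z[\Pi_k]$ lies in every $I^r$, and so it is zero. This says that $\langle u\cup u,\xi\rangle=0$. By Lemma~\ref{lem:Q}(3), the image of $\xi$ in $H_4(C(Z^{(k)})/F^3)$ comes from
\[
T_k:=H_4(C(N_n\rtimes\Pi_k)/F^3).
\]

By Proposition~\ref{prop:bar}(a), $T_k$ has a natural filtration by subquotients of $H_{4-q}(\Pi_k;\wedge^qN_n)$, for $q=0,1,2$. Each $\wedge^qN_n$ is an iterated extension of trivial modules $\Z$, and $4-q\geq2$. So $\{T_k\}$ is pro-zero. For large $k$ it follows that $\xi$ maps to zero in $H_4(C(Z_n)/F^3)$. This group is $H_4(Z_n)$ by Lemma~\ref{lem:Q}(1). Hence $\theta(f)=0$, and $f$ is trivial by Theorem~\ref{thm:main}. \qed

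\section{The kernel of the Kirk invariants: Proof of Theorem~\ref{thm:kirk}}\label{sec:lie}

It remains to compute the homology of $\overline C$. We omit zero entries from multidegrees.

\begin{prop}\label{prop:lie}
\begin{enumerate}
\item Let $d\in\{0,1,2\}^4$ have $r$ entries equal to $2$. Then $H_*(L)_d$ is concentrated in dimensions at most two if $r\le1$, and in dimension three if $r=2$ or $r=3$.
\item $H_3(L)_{(2,2)}\cong H_3(L)_{(2,2,1)}\cong\Z$ and $H_3(L)_{(2,2,2)}\cong\Z\oplus(\Z/2)^2$.
\item $H_4(L)_{(2,2,2,2)}\cong(\Z/2)^3$.
\item At least one of $H_4(L)_{(2,2,2,2,1)}$ and $H_4(L)_{(2,2,2,2,2)}$ is infinite.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorems~\ref{thm:kirk} and~\ref{thm:sequence}]
We know that $\ker\sigma\cong H_4(\overline C)$, which is finitely generated. We compute it by Proposition~\ref{prop:bar}(b). For $n\le3$ it vanishes by (1). For $n=4$, the multidegree $(2,2,2,2)$ spans a subcomplex of $\overline C$, and by (1) the quotient has no homology above dimension three. So $H_4(\overline C)\cong(\Z/2)^3$ by (3). For $n\geq5$, statement (4) gives $H_4(\overline C)\otimes\Q\neq0$.

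For $n=3$, the multidegrees with $r\geq2$ span a subcomplex whose homology lies in dimension three. The quotient has no homology above dimension two. Hence $H_3(\overline C)$ contains $H_3(L)_{(2,2,2)}$, and the quotient is an iterated extension of six copies of $\Z$, one for each permutation of $(2,2,0)$ and of $(2,2,1)$. So $H_3(\overline C)\cong\Z^7\oplus(\Z/2)^2$.
\end{proof}

The rest of this section proves Proposition~\ref{prop:lie}.

\subsection{Eliminating a letter}
For a finite simple graph $\gG$, let $L_\gG$ be the free Lie ring on its vertices, modulo all brackets containing a repeated vertex or two adjacent vertices. Give each vertex weight 1 or 2, and let $[\gG]$ be the summand of $\wedge^*L_\gG$ of this multidegree. We write $\gD$ for an isolated vertex of weight 2. We write $\gV,\gE,\gT,\gP$ for a vertex, an edge, a triangle and a path on four vertices, all with weights 1. Juxtaposition means disjoint union. For example, $H_*(L)_{(2,2,1)}=H_*[\gD\gD\gV]$.

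There are three basic chain maps. \emph{Adding an edge} is a quotient map. For a vertex $x$ of type $\gD$, the \emph{polarization} $p_x:[\gD\gG]\to[\gE\gG]$ substitutes $x_1+x_2$ for $x$ and keeps the bilinear part. The \emph{identification} $q:[\gE\gG]\to[\gD\gG]$ substitutes $x$ for both $x_1$ and $x_2$.

Let $y$ be a vertex of weight $k$, and let $L'$ be the kernel of $L_\gG\to\Z y$. In the free Lie ring, the corresponding kernel is free on the elements $(\ad y)^jv$ with $v\neq y$ and $j\geq0$. This is Lazard elimination \cite[Ch.~II, \S2.9]{Bou}. So $L'$ is generated by the vertices $v\neq y$ and by the elements $v'=[y,v]$ for $v$ not adjacent to $y$. Its only relations kill the brackets whose multidegree is forbidden in $L_\gG$. Thus $L'$ again belongs to a graph. In this graph $v'$ is adjacent to $v$, to the neighbors of $v$ and of $y$, and to all other primed vertices.

Since $\wedge^*L_\gG=\wedge^*L'\oplus(y\wedge\wedge^*L')$, we obtain
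\begin{equation}\label{eq:cone}
[\gG]=\operatorname{Cone}(\ad y:C^{(k-1)}\ra C^{(k)}).
\end{equation}
Here $C^{(j)}\subset\wedge^*L'$ is the part with $j$ primes and the given weights at the other letters. It splits according to which letters carry the primes, and $\ad y$ is the derivation which adds one prime.

In particular, $[\gG\gV]$ is the cone of a map from $[\gG]$ to a sum with one term for each vertex of $\gG$. The component at a vertex of weight 1 is the identity, and at a vertex of type $\gD$ it is the polarization. If $\gG$ has a vertex of weight 1, then $[\gG\gV]$ is therefore equivalent to a sum of copies of $[\gG]$ and of its polarized versions.

Now $[\gV\gV]$ is acyclic, $[\gD]=0$, and $[\gD\gV]=[\gE]$ is $\Z$ in dimension two. By induction, $[\gV^j]$ is acyclic for $j\geq2$, while $[\gE\gV^j]$ and $[\gD\gV^j]$ have homology only in dimension two. This settles $r\le1$.

\subsection{Two letters of weight two}\label{sec:two}
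Let $\gE\gE$ have the edges $x_1x_2$ and $w_1w_2$, and put
\[
c_{ab}=x_{3-a}\wedge w_{3-b}\wedge[x_a,w_b].
\]
The complex $[\gE\gE]$ has ranks $1,4,2$ in dimensions $4,3,2$, and the $c_{ab}$ form a basis in dimension three. We have
\[
\partial c_{ab}=-[x_{3-a},w_{3-b}]\wedge[x_a,w_b],\qquad
\partial(x_1\wedge x_2\wedge w_1\wedge w_2)=\pm(c_{11}+c_{22}-c_{12}-c_{21}).
\]
So the homology is $\Z$, in dimension three, generated by $c_{11}+c_{22}\sim c_{12}+c_{21}$. This class is invariant under all automorphisms of $\gE\gE$.

Adding the edge $x_1w_1$ gives $\gP$. Adding $x_1w_2$ as well gives a triangle with a pendant edge. By the same formulas, both quotient maps are isomorphisms on homology, and we use them to fix generators. Adding $x_1w_1$ and $x_2w_2$ gives a square, whose complex is acyclic.

The complexes $[\gE\gD]$ and $[\gD\gD]$ also have homology $\Z$, in dimension three. The generators are $x_2\wedge w\wedge[x_1,w]+x_1\wedge w\wedge[x_2,w]$ and $x\wedge w\wedge[x,w]$. In these generators,
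\begin{equation}\label{eq:pq}
[\gD\gD]\xrightarrow{\,p=1\,}[\gE\gD]\xrightarrow{\,p=2\,}[\gE\gE]\xrightarrow{\,q=1\,}[\gE\gD]\xrightarrow{\,q=2\,}[\gD\gD].
\end{equation}
Thus $H_*[\gD\gD\gV]$ is the cokernel of the diagonal $\Z\to\Z^2$, in dimension three. Furthermore, $[\gD\gD\gV\gV]\simeq[\gE\gD\gV]^2$ and $[\gE\gD\gV]\simeq[\gE\gD]\oplus[\gE\gE]$. This settles $r=2$.

\subsection{Three letters of weight two}
We apply \eqref{eq:cone} to the last vertex $y$ of four graphs. Every summand of $C^{(1)}$ and $C^{(2)}$ appears in Section~\ref{sec:two}. In each case the map $H_3C^{(1)}\to H_3C^{(2)}$ is injective, so the homology of the cone is its cokernel, in dimension three.

\smallskip
\emph{The graph $\gE\gE\gD$.} The group $H_3C^{(2)}$ has one generator $\{v,w\}$ for each pair of vertices of $\gE\gE$. The summand of $C^{(1)}$ with $v$ primed gives the relation $\sum_{w\neq v}\{v,w\}=0$. The map is thus the unsigned incidence matrix of the complete graph on four vertices. It is injective because this graph is connected and contains a triangle.

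\emph{The graph $\gP\gD$.} The description is the same, except that the pair of endpoints of $\gP$ gives a square and contributes nothing. The remaining five pairs still form a connected graph containing a triangle.

\emph{The graph $\gE\gD\gD$}, with vertices $x_1,x_2,w,y$. The summands of $C^{(2)}$ with primes $x_1'x_2'$ and $w'w'$ are copies of $[\gE\gD]$, with generators $\alpha$ and $\beta$. The summand with primes $x_a'w'$ is a copy of $[\gP]$, with generator $\gamma_a$. We have $C^{(1)}=[\gE\gD]^2\oplus[\gE\gE]$, and \eqref{eq:pq} gives the independent relations
\[
\alpha+2\gamma_1=0,\qquad\alpha+2\gamma_2=0,\qquad\beta+\gamma_1+\gamma_2=0.
\]
So $H_3[\gE\gD\gD]\cong\Z\oplus\Z/2$, generated by $\gamma_1$ and the torsion element $\tau=\gamma_1-\gamma_2$.

\emph{The graph $\gD\gD\gD$}, with vertices $x,w,y$. The primes $x'x'$, $w'w'$ and $x'w'$ give $[\gD\gD]$, $[\gD\gD]$ and $[\gP]$, with generators $a,b,c$. Here $C^{(1)}=[\gE\gD]^2$, and the relations are
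\[
2a+2c=0,\qquad2b+2c=0.
\]
So $H_3[\gD\gD\gD]\cong\Z\oplus(\Z/2)^2$, generated by $c$, $a+c$ and $b+c$. This completes the proof of (2).

\smallskip
Polarization commutes with $\ad y$. So $p_x$ sends $a,b,c$ to $\alpha,\beta,\gamma_1+\gamma_2$. Thus $p_x(c)$ has infinite order, $p_x(a+c)=\tau$, and the kernel of $p_x$ is generated by $b+c$. By symmetry, the kernel of $p_w$ is generated by $a+c$. These kernels intersect in zero. Hence $[\gD\gD\gD\gV]$, which is the cone of $[\gD\gD\gD]\to[\gE\gD\gD]^3$, has homology only in dimension three. This completes the proof of (1).

\subsection{Four letters of weight two}
By \eqref{eq:cone},
\[
[\gD^4]=\operatorname{Cone}\bigl([\gE\gD\gD]^3\ra[\gD\gD\gD]^3\oplus[\gP\gD]^3\bigr).
\]
All the summands have homology only in dimension three, so $H_4[\gD^4]$ is the kernel of the map on $H_3$. The component into $[\gD\gD\gD]^3$ is $q\oplus q\oplus q$. As $q(\gamma_1)=q(\gamma_2)=c$ has infinite order, its kernel is $\langle\tau\rangle^3$.

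Each nonzero component $[\gE\gD\gD]\to[\gP\gD]$ polarizes one of the two vertices of type $\gD$ and then adds an edge. In $H_3[\gE\gE\gD]$ we have
\[
p_w(\gamma_a)=\{x_a,w_1\}+\{x_a,w_2\}=-\{x_1,x_2\}\qquad(a=1,2),
\]
so $p_w(\tau)=0$. Since $\tau$ is the only nonzero torsion element, it is fixed by the exchange of $w$ and $y$. Hence $p_y(\tau)=0$ as well. The kernel is therefore $\langle\tau\rangle^3\cong(\Z/2)^3$, which proves (3).

\subsection{Five letters}
We now use rational coefficients, and first show that $H_4[\gT\gD\gD]\neq0$. The complex $[\gT]$ has rank one. So $[\gT\gD]$ is the cone of the unsigned incidence matrix of a triangle, and is acyclic.

Let $\gT^+$ be a triangle with a pendant path of two edges. Eliminate the end of this path. In \eqref{eq:cone}, one of the three components is an isomorphism. The other two summands belong to the complete graph on four vertices minus an edge. The complex of that graph is an isomorphism between two groups of rank one, so $[\gT^+]$ is acyclic. Now
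\[
[\gT\gD\gD]=\operatorname{Cone}\bigl([\gT\gD]^3\oplus[\gT\gE]\ra[\gT\gD]^4\oplus[\gT^+]^3\bigr),
\]
and hence $H_4[\gT\gD\gD]\cong H_3[\gT\gE]$. The complex $[\gT\gE]$ has ranks $1,6,6$ in dimensions $5,4,3$, and is zero otherwise. Its top differential is nonzero, so $H_3[\gT\gE]\neq0$.

Next let $\gP$ be the path $v_1v_2v_3v_4$, and eliminate $v_4$ from $\gP\gD\gD$. The component of \eqref{eq:cone} which primes $v_2$ is an isomorphism. The summand in which $v_1$ is primed is $[\gT\gD\gD]$. So $H_4[\gP\gD\gD]\neq0$. Finally,
\[
[\gD^4\gV]=\operatorname{Cone}\bigl([\gD^4]\to[\gE\gD^3]^4\bigr),\qquad
[\gD^5]=\operatorname{Cone}\bigl([\gE\gD^3]^4\to[\gD^4]^4\oplus[\gP\gD\gD]^6\bigr),
\]
and $H_4[\gD^4]$ is rationally zero. If $H_4[\gE\gD^3]\neq0$, the first formula gives $H_4[\gD^4\gV]\neq0$. If $H_4[\gE\gD^3]=0$, the second gives $H_4[\gD^5]\neq0$. This proves (4), and with it Proposition~\ref{prop:lie}. \qed

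\section{Appendix: Polynomial cochains and the proof of Proposition~\ref{prop:bar}}

\subsection{Coordinates on the Milnor group}
Let $a,b\in L$ be homogeneous. Every product in $R$ which contains $a$ twice, or $b$ twice, is zero. Hence
\begin{equation}\label{eq:comm}
(1+a)(1+b)(1+a)^{-1}(1+b)^{-1}=1+[a,b],
\end{equation}
and $(1+a)(1+b)=1+a+b$ if $a$ and $b$ have the same multidegree. It follows that $g_b:=1+b$ lies in $G$.

Choose a homogeneous basis $\{b\}$ of $L$, ordered by nondecreasing total degree. By collecting factors with these identities, we write each element of $G$ uniquely as an ordered product
\[
\prod_bg_b^{t_b}=\prod_b(1+t_bb),\qquad t_b\in\Z.
\]
The identities also hold with indeterminate coefficients. So the group law is polynomial in these coordinates, and it is homogeneous if $t_b$ is given the multidegree of $b$. The $g_b$ which involve $X_i$ form a basis of $N_i$.

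Let $\mathcal P^k$ be the group of integer-valued polynomial functions on $G^k$. These groups form a subcomplex of the cochains of $G$. Put $\widehat C_k=\Hom(\mathcal P^k,\Z)$. The products $\prod_b\binom{t_b}{r_b}$ form a basis of $\mathcal P^1$. They are dual to the ordered \emph{monomials} $\prod_b(g_b-1)^{r_b}$, to which we give the multidegree $\sum r_b\deg b$. Thus $\widehat C_k$ consists of all infinite linear combinations of $k$-fold tensor products of monomials.

By homogeneity of the group law, the differential of $\widehat C$ does not lower any $d_i$. By \eqref{eq:comm} and the Poincar\'e--Birkhoff--Witt theorem, $b\mapsto g_b-1$ identifies the enveloping ring $U(L)$ with the associated graded ring of $\widehat C_1$. So the associated graded complex of $\widehat C$ is the bar complex of $U(L)$, and its homology is $H_*(L)$.

The next lemma is a form of the known fact that polynomial cochains compute the cohomology of such groups, compare Ekedahl \cite{Ek}.

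\begin{lem}\label{lem:poly}
Evaluation $C(G)\to\widehat C$ is a quasi-isomorphism. The same holds with a free abelian group of finite rank in place of $G$.
\end{lem}

\begin{proof}
Let $V$ be a trivial module. The last $g_b$ is central, and $g_b-1$ acts on $\mathcal P^1\otimes V$ as the difference operator in $t_b$. This operator is onto, and its kernel is the corresponding module for $G/\langle g_b\rangle$. By the Hochschild--Serre spectral sequence and induction, $H^j(G;\mathcal P^1\otimes V)=0$ for $j>0$.

With the diagonal action, $\mathcal P^{k+1}$ is a module of this form. So the polynomial part $\Z\to\mathcal P^1\to\mathcal P^2\to\cdots$ of the standard resolution is an acyclic resolution. Taking invariants, we see that $\mathcal P^*\to\Hom(C(G),\Z)$ is a quasi-isomorphism. Both $\mathcal P^*$ and $C(G)$ are free, and their homology is finitely generated in each dimension. Hence the adjoint map is a quasi-isomorphism too.
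\end{proof}

\subsection{Proof of (a)}
Consider the bijection
\[
(a_1g_1,\dots,a_kg_k)\longmapsto(g_1,\dots,g_k;\ a_1,\ g_1\cdot a_2,\ \dots,\ g_1\cdots g_{k-1}\cdot a_k).
\]
It identifies $C(A\rtimes\pi)$ with the diagonal of the bisimplicial group $C_k(\pi;\Z[A^l])$. It is linear over each point of $\pi^k$, so it takes $F^s$ to the diagonal of $C_k(\pi;F^sC_l(A))$. The Eilenberg--Zilber theorem gives the first claim.

For the second, we may assume that $A$ has finite rank, by passing to a direct limit. The associated graded complex of $C(A)$ is the bar complex of the symmetric algebra on $A$. So $F^s/F^{s+1}$ has homology $\wedge^sA$, in dimension $s$. Hence $C(A)/F^s$ has no homology in dimensions $\geq s$, and the completion of $F^s$ has none in dimensions $<s$. The completion of $C(A)$ is the complex $\widehat C$ of $A$. By Lemma~\ref{lem:poly}, $F^s$ therefore has the same homology as its completion. The claim follows.

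\subsection{Proof of (b)}
Let $\widehat F_i^s\subset\widehat C$ be the part with $d_i\geq s$. A polynomial of $i$th degree less than $s$ restricts to a polynomial of degree less than $s$ on each coset of $N_i^k$. So it vanishes on $F_i^s$, and $F_i^s$ maps into $\widehat F_i^s$.

A tensor product of monomials with $d_i\geq s$ lies in $F_i^s$. Moreover, $g_b^t\equiv\sum_{r<s}\binom tr(g_b-1)^r$ modulo $(g_b-1)^s$, for all $t\in\Z$. So the tensor products with all $d_i<s$ span $C(G)/\sum_iF_i^s$. They form a basis of $\widehat C/\sum_i\widehat F_i^s$. Hence
\begin{equation}\label{eq:same}
C(G)/\textstyle\sum_iF_i^s\cong\widehat C/\sum_i\widehat F_i^s.
\end{equation}
This gives the integral statements. The rational dual of this complex consists of the rational polynomials with all $d_i<s$. It is the direct sum of its homogeneous subcomplexes, which gives the last statement.

\subsection{Proof of (c)}
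Write $C=C(G)$. We first check that $C/F_i^s\to\widehat C/\widehat F_i^s$ is a quasi-isomorphism. By the proof of (a), $F_i^q/F_i^{q+1}$ is the diagonal of $C_k(G_i)\otimes\operatorname{Sym}^q(N_i^l)$, with twisted differential. The bijection used there is polynomial in both directions, and linear over each point of $G_i^k$. So $\widehat F_i^q/\widehat F_i^{q+1}$ is the diagonal of $\widehat C_k(G_i)\otimes\operatorname{Sym}^q(N_i^l)$. For fixed $l$, the module $\operatorname{Sym}^q(N_i^l)$ is an iterated extension of trivial modules $\Z$. The claim now follows from Lemma~\ref{lem:poly} for $G_i$.

There is an exact sequence
\[
0\ra K^s\ra\ker(C^{\oplus n}\to C)\ra\bigoplus_iC/F_i^s\ra C/\textstyle\sum_iF_i^s\ra0.
\]
It maps to the corresponding sequence for $\widehat C$. By Lemma~\ref{lem:poly}, the previous paragraph and \eqref{eq:same}, the map is a quasi-isomorphism on the last three terms. So $K^s\to\widehat K^s$ is one too.

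The complex $\widehat K^s$ is complete for the filtration by total degree. Suppose that exactly $r$ entries of $d$ are at least $s$. The graded piece of $\widehat K^s$ in multidegree $d$ is zero if $r\le1$. Otherwise its homology is a sum of $r-1$ copies of $H_*(L)_d$. It remains to show that $H_k(L)_d=0$ for $k\le s$, whenever $d_i,d_j\geq s$ with $i\neq j$.

Each factor of a wedge in $\wedge^kL$ contains a given letter at most once. So the only case to consider is $k=s=d_i=d_j$. Then all factors lie in the abelian ideal $\mathfrak n$ generated by $X_i$. For $\omega\in\wedge^s\mathfrak n$, the boundary of $X_l\wedge\omega$ is $\pm(\ad X_l)\omega$. Modulo boundaries, we may therefore move the operators $\ad X_l$ from the first factor to the other factors, until the first factor is $X_i$. But a wedge $X_i\wedge b_2\wedge\dots\wedge b_s$ contains $X_j$ at most $s-1$ times. So every chain of multidegree $d$ in $\wedge^sL$ is a boundary. \qed

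\end{document}
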